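\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\bght}{bigheight}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{projdim}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\St}{St}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}

\begin{document}

\title[Generators in a Given Degree]{Generators in a Given Degree: Order of Growth and Applications to Stillman's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest number of minimal generators of degree $j$ of a homogeneous prime ideal of height $h\gs 2$, in any number of variables, is $h^{2^{\Theta(j)}}$. The upper bound holds for every ideal whose associated primes have height at most $h$, and for quadrics we find the optimal value $h^2$. The lower bound shows that the doubly exponential growth in a theorem of Caviglia and De Stefani is unavoidable. As applications, we prove that Stillman's bound for forms of degree $d$ is at least a tower of exponentials of height about $d$, and that no tower of fixed height bounds the regularity of a prime ideal in terms of its multiplicity.
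\end{abstract}

\maketitle

\section{Introduction}

It has been known since Macaulay that the height of a prime ideal does not bound its number of generators; see \cite{Moh} and \cite{GPV} for examples in three variables. The picture changes if the generators are counted one degree at a time. By a theorem of Castelnuovo, a nondegenerate homogeneous prime of height $h$ over an algebraically closed field contains at most $\binom{h+1}{2}$ independent quadrics. Caviglia and De Stefani \cite{CDS} asked how many minimal generators of a given degree $j$ a prime ideal can have. They proved the bound $h^{2^{j+1}-3}$, which does not depend on the field or on the number of variables. Their method also covers radical ideals.

This leaves the order of growth undetermined. A product of $j$ linear ideals of height $h$ in disjoint variables has only $h^j$ generators, and we know of no earlier example with doubly exponential behavior. The goal of this article is to close this gap.

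We construct, over every field, prime ideals of any height $h\gs 2$ with at least $h^{2^{j/14-34}}$ minimal generators of degree $j$, for all $j\gs 490$ (Theorem \ref{lower}). In the other direction, we show that an ideal whose associated primes have height at most $h$ has fewer than $(2h)^{2^{j-1}}$ minimal generators of degree at most $j$ (Theorem \ref{upper}). This lowers the exponent of \cite{CDS} and removes the assumption that the ideal is radical. For $j=2$ the optimal bound for such ideals is $h^2$ (Theorem \ref{quadrics}).

Our upper bound has a parallel in the method used by Dao and Monta\~no \cite{DM} to study symbolic powers. For a module $M$ of positive dimension over a local ring and a superficial sequence $\underline x$ of length $\dim M-1$, they prove
\begin{equation}\label{DMineq}
\mu(M)\ls e(M)+\mu\big(H^0_\fm(M/\underline xM)\big)
\end{equation}
\cite[Proposition 3.1]{DM}. Thus generators are accounted for by a rank and by the torsion that appears on cutting with general elements. They then estimate the two terms separately for a whole system of ideals. A similar division appears here degree by degree, with the big height as the controlling invariant, as it is for monomial ideals in \cite[Theorem 4.1]{DM}. For the upper bound we show that cutting creates no torsion in degrees at most $j$ until a bounded number of variables is left, and we keep track of the rank. For the lower bound we hide an ideal with many generators in the socle of a quotient by an ideal with few generators, and we repeat.

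The same construction applies to Stillman's problem \cite[Problem 3.14]{PS}. Ananyan and Hochster \cite{AH1} proved that the projective dimension of an ideal generated by $N$ forms of degree at most $d$ is bounded in terms of $N$ and $d$. In \cite{AH2} they conjectured that for fixed $d$ the growth in $N$ is polynomial. The explicit upper bounds of Caviglia, Liang, and Meng \cite{CLM} are towers of exponentials whose height is cubic in $d$. The best lower bounds we know of are of order $N^d$ for fixed $d$ \cite{Mc}, and $\sqrt d^{\sqrt d-1}$ for three forms \cite{Be}. We show that towers are necessary: for even $d$ the bound is at least a tower of height $d-2$ (Theorem \ref{tower} and Corollary \ref{three}). In particular, the polynomial bound fails for quartics. We deduce a similar statement for the regularity of prime ideals (Corollary \ref{regprime}).

We do not determine the constant hidden in $\Theta(j)$, nor the exact height of the tower. These and related questions are collected in the last section.

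\section{Notation and preliminary results}

Throughout, $k$ is a field and $S$ is a standard graded polynomial ring over $k$ with irrelevant ideal $\fm$. Ideals are homogeneous. For a graded module $M$ we set
$$\beta_{i,D}(M)=\dim_k\Tor_i^S(M,k)_D\qquad\text{and}\qquad\beta_{i,\ls D}(M)=\sum_{l\ls D}\beta_{i,l}(M).$$
In a list of generators we allow the zero form, which may be assigned any degree. An ideal is \emph{absolutely prime} if it is prime after every extension of $k$. We write $\bght I$ for the largest height of an \emph{associated} prime of $S/I$.

\begin{definition}
Let $g(h,j)$ be the supremum of $\beta_{0,j}(I)$ over all polynomial rings over $k$ and all ideals $I$ with $\bght I\ls h$. Let $p(h,j)$ be the same supremum taken over absolutely prime ideals of height $h$.
\end{definition}

\begin{remark}\label{field}
Extending $k$ to its algebraic closure changes neither the graded Betti numbers nor the big height. Hence, to prove upper bounds we may assume $k$ is infinite.
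\end{remark}

Let $S=S'[y]$, where $y$ is a nonempty finite set of variables. We bigrade $S$ by the degree in $y$ and the degree in the variables of $S'$. If $J$ is a bihomogeneous ideal, we denote by $(S/J)_{[s]}$ the component of $y$-degree $s$. It is a graded $S'$-module.

\begin{definition}
An ideal $J'\subseteq S'$ is a \emph{layer} of $J$, at level $s$, if $(S/J)_{[s]}\cong S'/J'$ as graded $S'$-modules.
\end{definition}

\begin{lemma}\label{layer}
Let $J\subseteq S'[y]$ be bihomogeneous and set $L=(S/J)_{[s]}$.
\begin{enumerate}
\item $\beta_{i,\ls D}(L)\ls \dim_k k[y]_s\cdot\beta_{i,\ls D+s}(S/J)$ for all $i$ and $D$.
\item If $\beta_{i,D}(L)\ne0$, then $\beta_{i,D'}(S/J)\neq0$ for some $D'\gs D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $y$-degree $s$ of the minimal bigraded free resolution of $S/J$ is a graded free $S'$-resolution of $L$. A summand $S(-e,-l)$, whose generator has total degree $e+l$, contributes nothing if $e>s$. Otherwise it contributes $\dim_k k[y]_{s-e}\ls\dim_k k[y]_s$ copies of $S'(-l)$. Both statements follow.
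\end{proof}

The next result gives two ways of producing layers. The idea in (2) is due to McCullough \cite{Mc}, who used monomial complete intersections and took the $f_i$ to be variables. A nested version appears in \cite{Be}. What is new below is that we apply (2) again to the equations of $B$, with a different number of variables at each step, and that we also use algebras of small socle degree.

\begin{prop}\label{compress}
Let $f_1,\ldots,f_r\in S'$ be forms and $K\subseteq S'$ an ideal. Set $J'=(f_1,\ldots,f_r)+K$.
\begin{enumerate}
\item If $y$ is a single variable and $s_1,\ldots,s_r\gs0$, then $J'$ is a layer of
$(y^{s_1}f_1,\ldots,y^{s_r}f_r)+KS$ at level $\max_i s_i$.
\item Assume the $f_i$ have the same degree. Let $B=k[y]/Q$ be a graded Artinian Gorenstein algebra of socle degree $s$, and let $u_1,\ldots,u_r\in k[y]_a$ be linearly independent in $B$. Then $J'$ is a layer at level $s$ of
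$$J=QS+(u_1f_1+\cdots+u_rf_r)+KS.$$
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is clear. For (2), fix a generator $\sigma$ of $B_s$ and write $vu=\langle v,u\rangle\sigma$ for $v\in B_{s-a}$ and $u\in B_a$. Then $(S/J)_{[s]}$ is the quotient of $\sigma S'$ by $\sigma K$ and the elements $\sigma\sum_i\langle v,u_i\rangle f_i$ with $v\in B_{s-a}$. Since the pairing is perfect, the vectors $(\langle v,u_i\rangle)_i$ fill $k^r$.
\end{proof}

In the situation of (2) we say that $f_1,\ldots,f_r$ have been \emph{compressed} by $B$. We use the following algebras.

\begin{example}\label{algebras}
\begin{enumerate}
\item $B_1(r)=k[y_1,y_2]/(y_1^r,y_2^r)$ has socle degree $2r-2$. Using the monomials of degree $r-1$, it compresses $r$ forms.
\item $B_2(n)=k[y_1,\ldots,y_n]/(y_1^2,\ldots,y_n^2)$ compresses $\binom n2$ forms, using the squarefree monomials of degree two.
\item For $n\gs6$ let
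$$C=k[y_1,\ldots,y_n]/(y_iy_l,\ y_i^2-y_1^2\mid i\ne l).$$
This algebra is Gorenstein with Hilbert function $(1,n,1)$. Hence $B_3(n)=C^{\otimes6}$ is Gorenstein of socle degree $12$. It has $6n\ls n^2$ variables and is defined by $6\big(\binom{n+1}2-1\big)\ls n^3$ quadrics. Using the products of one variable from each factor, it compresses $n^6$ forms.
\end{enumerate}
\end{example}

To pass from syzygies to generators of primes we use Rees algebras, as in \cite{CCMPV}, together with a variant of the step-by-step homogenization of \cite{MP}.

\begin{prop}\label{rees}
Let $J\subset S$ be minimally generated by forms $f_0,\ldots,f_h$ of positive degree, with $h\gs1$, and let $e\gs0$. There is an absolutely prime ideal $P$ of height $h$ in a standard graded polynomial ring $R$ such that
$$\beta_{i,D+e}(P)\gs\beta_{i+2,D}(S/J)\qquad\text{for all $i\gs0$ and all $D$.}$$
\end{prop}

\begin{proof}
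Let $R_0=S[T_0,\ldots,T_h]$ with $\deg T_i=e_i:=\deg f_i+e$. Let $P_0$ be the kernel of the map $R_0\to S[\tau]$ given by $T_i\mapsto f_i\tau$. It is absolutely prime of height $h$, and it is homogeneous both for this grading and for the $T$-degree. Its component of $T$-degree $0$ vanishes. Its component of $T$-degree $1$ is the module of syzygies of $f_0,\ldots,f_h$, shifted by $e$. Therefore the $T$-degree $1$ part of the minimal free resolution of $P_0$ is the minimal $S$-free resolution of this module, and the inequalities hold for $P_0$.

Let $R=S[a_i,b_i,c_i\mid 0\ls i\ls h]$ be standard graded, and map $R_0\to R$ by
$$T_i\mapsto a_i^{e_i}+b_ic_i^{e_i-1}.$$
These forms are monic in the $a_i$, so $R$ is a graded free $R_0$-module. Hence $P=P_0R$ has the same height and graded Betti numbers as $P_0$.

If $\Lambda$ is a domain, $T\in\Lambda$, and $m\gs1$, then $\Lambda[a,b,c]/(a^m+bc^{m-1}-T)$ is free over $\Lambda[b,c]$. It therefore embeds in its localization at $c$, which is the domain $\Lambda[a,c^{\pm1}]$. Applying this $h+1$ times, we see that $R/P$ is a domain. The same argument works over every extension of $k$.
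\end{proof}

\section{Main results}

We start with the upper bound. In the next two lemmas $k$ is infinite and $S$ has $n$ variables. A \emph{linear subring} is a $k$-subalgebra $A\subseteq S$ generated by linear forms. An \emph{$A$-pair} $(F,N)$ consists of a graded free $A$-module $F$, with finite dimensional components in positive degrees only, and a graded submodule $N$ such that $F/N$ embeds in a graded free $A$-module. We set
$$\rho_F(t)=\sum_l\dim_k(F/A_+F)_l\,t^l.$$
This series is analogous to the term $e(M)$ in \eqref{DMineq}. We write $\preceq$ for coefficientwise inequality of power series.

We need the direct summand theorem of Hochster \cite{Ho}: a regular ring containing a field is a direct summand, as a module, of every module-finite extension ring.

\begin{lemma}\label{start}
Let $I$ be a nonzero proper ideal and $h=\bght I$. There are a linear subring $A$ of dimension $n-h$ and an $A$-pair $(F,I)$ such that $S=A\oplus F$ and $\rho_F=(1-t)^{-h}-1$.
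\end{lemma}

\begin{proof}
Let $I=\bigcap_iQ_i$ be an irredundant homogeneous primary decomposition and $P_i=\sqrt{Q_i}$, where $P_1$ has height $h$. Choose $n-h$ linear forms that are part of a system of parameters of every $S/P_i$, and let $A$ be the ring they generate. For each $i$, extend them to a linear system of parameters of $S/P_i$, generating a ring $A_i\supseteq A$. The module $S/Q_i$ is finite and torsion-free over $A_i$, so it embeds in a graded free $A_i$-module. As $A_i$ is free over $A$, it follows that $S/I\subseteq\bigoplus_iS/Q_i$ embeds in a graded free $A$-module.

The extension $A\subseteq S/P_1$ is finite, so it has an $A$-linear retraction. The degree zero component of this map is again a retraction. Let $F$ be the kernel of the resulting map $S\to S/P_1\to A$. Then $I\subseteq F$ and $S=A\oplus F$. Moreover, $F\cong S/A$ is free with the stated series, and $F/I\subseteq S/I$.
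\end{proof}

The following lemma splits off a free summand at the cost of at most one variable.

\begin{lemma}\label{peel}
Let $(F,N)$ be an $A$-pair and let $v\in F$ be a nonzero homogeneous element of the least possible degree $l$. There are a linear subring $A'\subseteq A$ with $\dim A'\gs\dim A-1$ and an $A'$-pair $(F',N')$ such that
$$F=Av\oplus F',\qquad \rho_{F'}\preceq\frac{\rho_F-t^l}{1-t},$$
and either $N=N'$ or $N=Av\oplus N'$.
\end{lemma}

\begin{proof}
The element $v$ is part of a homogeneous basis of $F$. If $v\in N$, we take $A'=A$, we let $F'$ be spanned by the rest of the basis, and we set $N'=N\cap F'$. Then $N=Av\oplus N'$ and $F'/N'\cong F/N$.

Assume $v\notin N$. Since $F/N$ embeds in a graded free module, there is a homogeneous $A$-linear map $\lambda\colon F\to A$ with $\lambda(N)=0$ and $f=\lambda(v)\neq0$. If $f$ is a constant, set $A'=A$ and $W=0$. Otherwise, after a linear change of variables and scaling, we have $A=A'[x]$ with $f$ monic in $x$. In this case let $W$ be the set of polynomials of $x$-degree less than $\deg f$. In both cases $A=fA\oplus W$ as graded $A'$-modules.

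Set $F'=\lambda^{-1}(W)$ and $N'=N$, so that $N'\subseteq F'$. Since $\lambda$ maps $Av$ isomorphically onto $fA$, we have $F=Av\oplus F'$. Thus $F'\cong F/Av$ is free over $A'$, and its series is $\rho_F-t^l$ or $(\rho_F-t^l)/(1-t)$. Finally, $F'/N'\subseteq F/N$ embeds in a graded free $A$-module, which is also free over $A'$.
\end{proof}

Here is our first main theorem. Part (2) is the vanishing of the torsion mentioned in the introduction. The power series bookkeeping in the proof is close in spirit to the cone decompositions of Dub\'e \cite{Du}.

\begin{thm}\label{upper}
Let $I$ be a nonzero proper ideal of $S=k[x_1,\ldots,x_n]$ with $\bght I\ls h$. Let $j\gs1$ and set $c=(2h)^{2^{j-1}}$.
\begin{enumerate}
\item $I$ has fewer than $c$ minimal generators of degree at most $j$.
\item If $k$ is infinite, there are independent linear forms $z_1,\ldots,z_m$, with $m\gs n-c$, such that $H^0_\fm\big(S/(I,z_1,\ldots,z_i)\big)$ vanishes in degrees at most $j$ for every $0\ls i<m$.
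\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $h=\bght I$ and, by Remark \ref{field}, that $k$ is infinite. Start with the pair of Lemma \ref{start} and apply Lemma \ref{peel} repeatedly. We call \emph{stage $l$} the set of steps in which $v$ has degree $l$. Each of them lowers $\dim_kF_l$ by one, so each stage is finite. We stop after stage $j$.

Define integers by $a_1=b_1=h$ and
$$c_l=a_l+b_l,\qquad a_{l+1}=c_l,\qquad b_{l+1}=b_lc_l.$$
We claim that at the beginning of stage $l$ we have
\begin{equation}\label{series}
\rho_F\preceq b_l\,t^l(1-t)^{-a_l}.
\end{equation}
For every $a\gs1$,
\begin{equation}\label{geom}
(1-t)^{-a}-1=t\sum_{i=1}^a(1-t)^{-i}\preceq a\,t(1-t)^{-a},
\end{equation}
which gives the case $l=1$. If \eqref{series} holds for $l$, then stage $l$ has at most $b_l$ steps. Hence at its end $\rho_F\preceq b_lt^l(1-t)^{-c_l}$. At that point $\rho_F$ has no term of degree $l$, so
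$$\rho_F\preceq b_lt^l\big((1-t)^{-c_l}-1\big)\preceq b_lc_l\,t^{l+1}(1-t)^{-c_l}$$
by \eqref{geom}. This proves the claim.

We have $c_1=2h$ and $c_{l+1}=c_l(1+b_l)\ls c_l^2$, so $c_j\ls c$. The total number of steps is at most $b_1+\cdots+b_j=c_j-h$.

Let $(F,N)$ be the final pair and $A=k[z_1,\ldots,z_m]$ the final ring. The module $F$ vanishes in degrees at most $j$. The ideal $I$ is generated by $N$ and by those elements $v$ for which the second alternative of Lemma \ref{peel} occurred. Therefore
\begin{equation}\label{steps}
\beta_{0,l}(I)\ls\text{the number of steps in stage }l,\qquad\text{for }l\ls j.
\end{equation}
This proves (1).

For (2), note that $m\gs n-h-(c_j-h)\gs n-c$. At each step the quotient $F/N$ is isomorphic to $F'/N'$ or to $Av\oplus F'/N'$. Hence, for the final pair, $S/I\cong G\oplus F/N$ as graded $A$-modules, with $G$ free. For $i<m$, the form $z_{i+1}$ is a nonzerodivisor on $G/(z_1,\ldots,z_i)G$. So the $\fm$-torsion of $S/(I,z_1,\ldots,z_i)$ lies in the other summand, which vanishes in degrees at most $j$.
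\end{proof}

Our second main theorem shows that the repeated squaring in this proof reflects the behavior of actual prime ideals.

\begin{thm}\label{lower}
Let $k$ be any field, $h\gs2$, and $j\gs490$. There is an absolutely prime ideal of height $h$, in a polynomial ring over $k$, with at least $h^{2^{j/14-34}}$ minimal generators of degree $j$.
\end{thm}

\begin{proof}
Set
$$n=\lfloor(h+214)^{1/3}\rfloor,\qquad q=\left\lfloor\frac{j-447}{14}\right\rfloor,\qquad n_l=n^{2^l},\qquad r=n_q^3.$$
Then $n\gs6$, $q\gs3$, and $h<(n+1)^3\ls n^4$. For an ideal $J$ in a polynomial ring $S$, we abbreviate $\beta_{2,\ls D}(S/J)$ by $\nu_D(J)$.

We first write down $r$ quadrics with many syzygies. Let $Z=(z_{ai})$ be a generic $9\times r$ matrix and let $w_1,\ldots,w_9$ be further variables. Let $J_q$ be generated by the quadrics $\sum_aw_az_{ai}$ for $1\ls i\ls r$. The component of $w$-degree $1$ of the quotient by $J_q$ is $\operatorname{coker}Z$. The cokernel of a generic matrix with more columns than rows is minimally resolved by the Buchsbaum--Rim complex \cite[Theorem A2.10]{Ei}. In homological degree two, this complex has $\binom r{10}$ generators, all of degree $10$. By Lemma \ref{layer},
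$$\nu_{11}(J_q)\gs\frac19\binom r{10}\gs\frac{r^{10}}{10^{11}}.$$

Next we construct $J_{q-1},\ldots,J_0$, so that $J_l$ is generated by $n_l^3$ quadrics and $q-l$ forms of degree $8$. Given $J_{l+1}$, we compress its $n_{l+1}^3=n_l^6$ quadrics by $B_3(n_l)$, taking for $K$ the ideal of its forms of degree $8$. The result $J_l$ has the required shape, and $J_{l+1}$ is a layer of it at level $12$. At most $n_l^2$ variables are added, so Lemma \ref{layer} gives
$$\nu_{D+12}(J_l)\gs\nu_D(J_{l+1})/n_l^{24}.$$
Since $\prod_{l<q}n_l^{24}\ls n_q^{24}=r^8$, we obtain
$$\nu_{12q+11}(J_0)\gs r^2/10^{11}.$$

Now multiply the quadrics of $J_0$ by the sixth power of a new variable. By Proposition \ref{compress}(1) and Lemma \ref{layer}, we get an ideal generated by $n^3+q$ forms of degree $8$ with $\nu_{12q+17}\gs r^2/10^{11}$. Compress $q+216$ of these forms by $B_1(q+216)$, which has socle degree $2q+430$. The resulting ideal $J\subset S$ has at most $n^3-213\ls h+1$ generators, and
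$$\nu_{14q+447}(J)\gs\frac{r^2}{10^{11}(2q+431)}.$$
We have $r\gs6^{3\cdot2^q}>10^{11}(2q+431)(14q+447)$. Indeed, this holds for $q=3$, and when $q$ increases by one the middle term is squared while the last one less than doubles. It follows that $\beta_{2,D}(S/J)\gs r$ for some $D\ls14q+447\ls j$.

Apply Proposition \ref{rees} to a minimal generating set of $J$, with $e=j-D$. We obtain an absolutely prime ideal of height at most $h$ with at least $r$ minimal generators of degree $j$. Adding quadrics $ab-c^2$ in disjoint new variables raises the height to $h$. This keeps the ideal absolutely prime and keeps these generators minimal. Finally,
$$r=n^{3\cdot2^q}\gs h^{2^{q-1}}\qquad\text{and}\qquad q-1\gs j/14-34.\qedhere$$
\end{proof}

Since $2h\ls h^2$, the two theorems give the order of growth.

\begin{cor}\label{growth}
Over every field, for all $h\gs2$ and $j\gs490$,
$$h^{2^{j/14-34}}\ls p(h,j)\ls g(h,j)\ls h^{2^j}.$$
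\end{cor}

If the degree of the syzygies is of no concern, Proposition \ref{compress} can be iterated much further. This leads to the two applications below.

\subsection{Stillman's problem}

Let $\St(N,d)$ be the supremum of $\pd S/J$ over all polynomial rings $S$ over $k$ and all ideals $J$ generated by at most $N$ forms of degree at most $d$. It is finite by \cite{AH1}. Set $\exp_0(x)=x$ and $\exp_{i+1}(x)=2^{\exp_i(x)}$.

\begin{thm}\label{tower}
Let $k$ be any field, $N\gs7$, and $d\gs2$ even. Set $x=\exp_{d-2}(N-5)$. There is an ideal $J$, generated by at most $N$ forms of degree at most $d$, with $\beta_{x,D}(S/J)\ne0$ for some $D\gs2x$. In particular, $\pd S/J\gs x$ and $\reg S/J\gs x$, and so
$$\St(N,d)\gs\exp_{d-2}(N-5).$$
\end{thm}

\begin{proof}
By Lemma \ref{layer}(2), the property ``$\beta_{x,D}\neq0$ for some $D\gs2x$'' passes from a layer of an ideal to the ideal itself. We argue by induction on $d$, for all $N$ at once. For $d=2$ we take the squares of $N-5$ variables.

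Assume the result holds for $d$, and let $N\gs7$. Set $M=\exp_2(N-5)+5$. By induction, there is an ideal $J'$ generated by $M$ forms of degree at most $d$ that has the property for
$$x=\exp_{d-2}(M-5)=\exp_d(N-5).$$
By Proposition \ref{compress}(1), we may assume that all these forms have degree $d$.

Let $m_0=4$ and $m_{l+1}=\binom{m_l}2$. We have $(m_1-1)/2\gs2$ and
$$\frac{m_{l+1}-1}{2}\gs\left(\frac{m_l-1}{2}\right)^2.$$
Hence $m_l\gs2\cdot2^{2^{l-1}}$ for $l\gs1$. In particular, for $q=N-4$ we get $m_q\gs2\exp_2(N-5)\gs M$.

We can therefore compress the generators of $J'$ by $B_2(m_{q-1})$. This gives $m_{q-1}$ quadrics and one form of degree $d+2$. Compress these quadrics by $B_2(m_{q-2})$, leaving the other generator untouched. They are replaced by $m_{q-2}$ quadrics and one quartic. Continue in this way down to $B_2(m_0)$. The final ideal is generated by $4$ quadrics, $q-1$ quartics, and one form of degree $d+2$, which is $N$ forms in all. Each ideal in the sequence is a layer of the next, so the final one has the property for $x$.
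\end{proof}

\begin{example}
The numbers $m_0,\ldots,m_5$ are $4$, $6$, $15$, $105$, $5460$, and $14903070$. For $0\ls l\ls5$ take $m_l$ variables $y_{l,a}$, indexed for $l\gs 1$ by the two-element subsets of the previous index set. Consider the nine forms
$$y_{0,1}^2,\ldots,y_{0,4}^2,\qquad\sum_{\{a,b\}}y_{l-1,a}\,y_{l-1,b}\,y_{l,\{a,b\}}^2\quad(1\ls l\ls4),\qquad\sum_{\{a,b\}}y_{4,a}\,y_{4,b}\,y_{5,\{a,b\}}.$$
They arise from the variables $y_{5,a}$ by five compressions. Hence $\St(9,4)\gs14903070$.
\end{example}

Towers already occur for three generators.

\begin{cor}\label{three}
For every even $d\gs2$ we have $\St(3,d+6)\gs\exp_{d-2}(2)$. More precisely, there is an ideal $J=(y_1^7,y_2^7,f)$ with $\deg f=d+6$ that satisfies the conclusion of Theorem \ref{tower} for $x=\exp_{d-2}(2)$.
\end{cor}

\begin{proof}
Take the ideal of Theorem \ref{tower} for $N=7$. Bring its generators to degree $d$ by Proposition \ref{compress}(1), compress them by $B_1(7)$, and apply Lemma \ref{layer}(2).
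\end{proof}

\subsection{The regularity of prime ideals}

McCullough and Peeva \cite{MP} disproved the Eisenbud--Goto conjecture by showing that the regularity of a nondegenerate prime is not bounded by any polynomial in its multiplicity. On the other hand, over an algebraically closed field, both the regularity and the projective dimension of such a prime are bounded by some function of the multiplicity \cite{CCMPV}. The next result shows that these functions outgrow every tower of fixed height, even in codimension two.

\begin{cor}\label{regprime}
Let $k$ be any field and $d\gs2$ even. There is an absolutely prime ideal $P\subset R$ of height two, containing no linear form, such that
$$e(R/P)\ls14(d+13),\qquad\reg P\gs\exp_{d-2}(2),\qquad\pd R/P\gs\exp_{d-2}(2)-1.$$
\end{cor}

\begin{proof}
Let $J=(y_1^7,y_2^7,f)$ and $x$ be as in Corollary \ref{three}. The form $f$ is nonzero, has degree $6$ in $y_1,y_2$, and has positive degree in the other variables. So the three generators are minimal. Let $P$ be given by Proposition \ref{rees} with $e=0$. Then $\beta_{x-2,D}(P)\neq0$ for some $D\gs2x$, which gives the last two inequalities.

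We use the notation of the proof of that proposition. Since $P_0\subseteq(T_0,T_1,T_2)$ and each $T_i$ has degree at least $7$, the ideal $P$ contains no linear form. The ideal $P_0$ contains
$$y_1^7T_1-y_2^7T_0\qquad\text{and}\qquad y_1^7T_2-fT_0,$$
of degrees $14$ and $d+13$. The first is irreducible and does not divide the second, so they form a regular sequence. By flatness, their images form a regular sequence in $P$. As $P$ has height two, $e(R/P)\ls14(d+13)$.
\end{proof}

\section{A sharp bound for quadrics}

In degree two the proof of Theorem \ref{upper} gives the exact answer. For prime ideals over an arbitrary field, the bound $2h^2+h$ is proved in \cite{CDS}. For intersections of linear ideals, the following result is due to Polishchuk and Wang \cite{PW}.

\begin{thm}\label{quadrics}
If $\bght I\ls h$, then $I$ has at most $h^2$ minimal generators of degree two. Moreover, $g(h,2)=h^2$.
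\end{thm}

\begin{proof}
We may assume $k$ is infinite and $h=\bght I\gs 1$, and we follow the proof of Theorem \ref{upper}. Write $\rho_F=r_1t+r_2t^2+\cdots$. Initially $r_1=h$ and $r_2=\binom{h+1}2$. By Lemma \ref{peel}, a step of stage $1$ replaces $r_1$ by $r_1-1$ and increases $r_2$ by at most $r_1-1$. At the end of this stage we therefore have
$$r_2\ls\binom{h+1}2+\binom h2=h^2.$$
Stage $2$ has $r_2$ steps, so the bound follows from \eqref{steps}. Equality holds for $(x_1,\ldots,x_h)\cap(y_1,\ldots,y_h)$.
\end{proof}

\begin{remark}
If $k$ has a separable quadratic extension $k(\theta)$, the bound is also attained by a prime ideal, through the familiar example of two conjugate linear spaces. Indeed, the contraction of $(x_1+\theta y_1,\ldots,x_h+\theta y_h)$ to $k[x,y]$ is a prime of height $h$. Over $k(\theta)$ it becomes the intersection of two linear ideals in disjoint sets of variables.
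\end{remark}

The exponent $2^{j-1}$ in Theorem \ref{upper} is also optimal for $j=3$.

\begin{example}
Let $u_1,\ldots,u_r$ be the quadratic monomials in $x_1,\ldots,x_h$, where $r=\binom{h+1}2$. In $k[x,z_1,\ldots,z_r]$ consider
$$I=(x_1,\ldots,x_h)^3+(z_au_b-z_bu_a\mid a<b).$$
As a $k[z]$-module, the quotient is the direct sum of a free module and a shifted copy of the ideal $(z_1,\ldots,z_r)$. It is thus torsion-free over $k[z]$, and so $I$ is primary to $(x_1,\ldots,x_h)$. It has more than $\binom r2$ minimal generators of degree three. Hence $g(h,3)$ has order $h^4$.
\end{example}

\section{Some open questions}

By Corollary \ref{growth}, the quantity $\log_hp(h,j)$ grows exponentially in $j$, with base between $2^{1/14}$ and $2$. We have made no attempt to optimize the first of these numbers.

\begin{question}
Does $\lim_{j\to\infty}\big(\log_hp(h,j)\big)^{1/j}$ exist? If so, what is its value, and is it the same for $g(h,j)$?
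\end{question}

In degree two, $p(h,2)$ and $g(h,2)$ both have order $h^2$. The example above, however, is not reduced.

\begin{question}
What is the order of $p(h,3)$ as $h\to\infty$?
\end{question}

The height of the tower in Theorem \ref{tower} is linear in $d$, whereas that of the upper bound in \cite{CLM} is cubic. Furthermore, our theorem gives nothing new for quadrics or cubics.

\begin{question}
Is $\St(N,d)$ bounded by $\exp_{Cd}(N)$ for some constant $C$? What are the orders of growth of $\St(N,2)$ and $\St(N,3)$?
\end{question}

\end{document}
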